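\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\df}{\stackrel{\rm def}{=}}
\newcommand{\eps}{\epsilon}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Wave operators in multidimensional Schr\"odinger evolution]{Existence of wave operators in multidimensional Schr\"odinger evolution with oscillating and with nonnegative potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the M{\o}ller wave operators for $-\Delta+V$ on $\R^d$ exist if $V$ is the divergence of a vector field decaying slightly faster than $|x|^{-1/2}$. No smoothness of $V$ is needed, and our logarithmic condition is optimal. For bounded $V\ge0$, we give a necessary and sufficient condition for existence of the wave operators in the mean.
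\end{abstract}

\maketitle

\section{Introduction}

Let $H_0=-\Delta$ and $H=H_0+V$. The wave operators
\[
W^\pm\df\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}
\]
exist as strong limits if $V=O(|x|^{-1-\eps})$. In dimension one, oscillation allows much slower decay, as was shown in \cite{dm}:

\begin{theorem}[{\bf Denisov--Mohamed}]\label{t0}
Consider $H$ and $H_0$ on $\R^+$ with the Dirichlet condition. If $V=Q'+q$, where $q\in L^1$, $Q'\in L^\infty$ and $Q\log(2+x)\in L^2$, then $W^\pm$ exist.
\end{theorem}

The proof relies on a Menchov--Rademacher inequality for Krein systems and is tied to ordinary differential equations. Here we obtain an analog in $L^2(\R^d)$ for every $d\ge1$ and find the exact logarithmic threshold. The same method tells us for which nonnegative potentials scattering takes place. From now on, $V$ is real and bounded.
\smallskip

{\bf Definition.} A function $w:\R^+\to[0,\infty)$ is short-range if it is bounded, nonincreasing and integrable.

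{\bf Definition.} We say that $Y(t)$ converges to $Y_\infty$ in the mean as $t\to\pm\infty$ if
\[
\lim_{T\to\infty}\frac1T\int_0^T\|Y(\pm t)-Y_\infty\|^2dt=0\,.
\]
Let $\mathcal M^\pm$ be the set of $f$ for which $e^{itH}e^{-itH_0}f$ converges in this sense. The wave operators exist in the mean if $\mathcal M^\pm=L^2(\R^d)$.
\smallskip

The set $\mathcal M^\pm$ is a closed subspace that reduces $H_0$. The limit, still denoted by $W^\pm$, is an isometry on it and intertwines $H_0$ with $H$. Thus, existence in the mean already implies that $H_0$ is unitarily equivalent to a part of $H$.

Our first main result is the following.

\begin{theorem}\label{t1}
Suppose that, in the sense of distributions,
\begin{equation}\label{dec}
V=\dv Q+|Q|^2+p+q\,,
\end{equation}
where $Q\in L^2_{\rm loc}$ is a real vector field, $0\le p\in L^1_{\rm loc}$, and $|q(x)|\le w(|x|)$ with short-range $w$. If
\begin{equation}\label{L2}
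\int_{\R^d}\frac{|Q|^2+p}{(1+|x|)^{d-1}}dx<\infty\,,
\end{equation}
then the wave operators exist in the mean. If, in addition,
\begin{equation}\label{log}
E(L)\df\int_{L<|x|<2L}\frac{|Q|^2+p}{|x|^{d-1}}dx=o\Bigl(\frac1{\log L}\Bigr),\quad L\to\infty\,,
\end{equation}
then they exist as strong limits.
\end{theorem}

For $d=1$, this contains Theorem \ref{t0}: integrable terms are relatively trace class, and the Dirichlet problem is the odd part of a problem with an even potential. We single out two consequences.

\begin{corollary}\label{c1}
Let $V=\dv Q+q$, where $|Q|^2+|q|\le w(|x|)$ and $w$ is short-range. Then $W^\pm$ exist in the mean. They exist as strong limits if also $|Q(x)|=o((|x|\log|x|)^{-1/2})$. In particular, this is so if $V=\dv Q$ with bounded $Q=O(|x|^{-1/2}\log^{-1/2-\eps}|x|)$, $\eps>0$.
\end{corollary}

\begin{corollary}\label{c2}
Suppose that $H_0\pm V\ge-C(1+|x|)^{-1-\eps}$ as quadratic forms, for both signs and some $\eps>0$. Then $W^\pm$ exist as strong limits.
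\end{corollary}

One cannot replace $o$ by $O$ in \eqref{log}.

\begin{theorem}\label{t2}
For every $d\ge1$, there is a smooth $V$ that satisfies the first hypothesis of Corollary \ref{c1}, with $|V|+|Q|=O((|x|\log|x|)^{-1/2})$, for which the strong limit $W^+$ does not exist.
\end{theorem}

Our second main result identifies $\mathcal M^\pm$ for all bounded nonnegative potentials. Let $B_s$ be the standard Brownian motion in $\R^d$.

\begin{theorem}\label{t3}
Suppose $V\ge0$. Let $\Sigma$ be the set of unit vectors $\omega$ such that
\[
\int_0^\infty V(B_s+s\omega)\,ds<\infty
\]
with positive probability. Then $f\in\mathcal M^\pm$ if and only if $\widehat f(\xi)=0$ for a.e.\ $\xi$ with $\pm\xi/|\xi|\notin\Sigma$. In particular, the wave operators exist in the mean if and only if $\Sigma$ has full measure.
\end{theorem}

Section 2 contains our main estimate, a convergence theorem for the Cook integral. Theorem \ref{t1} and its corollaries are proved in section 3, and Theorem \ref{t3} in section 4. The example for Theorem \ref{t2} is built in the Appendix.

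In dimension one, modified wave operators for $V\in L^p$, $p<2$, were constructed by Christ and Kiselev \cite{ck}, and limits averaged in time were considered in \cite{d09}. For Dirac operators, existence of wave operators is equivalent to the Szeg\H{o} condition \cite{bd}. Jacobi matrices are treated in \cite{dy}.

The weight in \eqref{L2} comes from Simon's conjecture \cite{si2} that $V^2(1+|x|)^{1-d}\in L^1$ forces the a.c.\ spectrum to fill $\R^+$. Becker and Yang recently disproved it \cite{by}, so some structure beyond decay is needed. For $V=\dv Q$ in $\R^3$, under conditions like those in Corollary \ref{c1}, Denisov \cite{d04,d19} proved that the a.c.\ spectrum does fill $\R^+$; see also \cite{lns}. The paper \cite{d19} also constructs wave operators for a wave equation. For Schr\"odinger evolution, existence results near the rate $|x|^{-1/2}$ without conditions on derivatives were known for random potentials, see Bourgain's theorem on the lattice \cite{bo} and the related work \cite{ros}. In $\R^3$, such potentials almost surely have the divergence form \cite{d04}, so Corollary \ref{c1} is a deterministic counterpart of these results. Assumptions on both $H_0\pm V$ were used to study the a.c.\ spectrum in \cite{dki,sa}. Denisov and Kupin \cite{dk} introduced Brownian motion with drift into the subject and obtained from it a sufficient condition for a.c.\ spectrum. To our knowledge, neither existence of wave operators nor a converse was known in their setting.

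Several ideas below are borrowed. Lemma \ref{l1} is a Combes--Thomas estimate \cite{ct} taken at the critical rate, and it exploits an operator pencil in the spirit of \cite{d08}. The use of Green's function away from the spectrum follows \cite{d04,dk}. The dyadic summation is that of Menchov and Rademacher, as in \cite{dm}, but we apply it to the square of the norm, which saves a logarithm. A logarithmically divergent phase, which drives Theorem \ref{t2}, also appears in \cite{d26}.
\medskip

{\bf Notation}
\begin{enumerate}
\item We write $r=|x|$, $\omega=x/r\in S$, where $S$ is the unit sphere, and $\mathcal D=\partial_r+\frac{d-1}{2r}$.
\item $\langle f,g\rangle=\int f\bar g$, $\|\cdot\|$ is the $L^2$ norm, $\widehat f$ is the unitary Fourier transform, and $R_z=(H-z)^{-1}$.
\item $\chi$ is a smooth nonincreasing function, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We put $\chi_L=\chi(r/L)$.
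\item Given $0<a<b$ and $\varphi\in C_c^\infty(a,b)$, the outgoing wave is
\[
\psi_t(r)\df\int e^{ikr-ik^2t}\varphi(k)\,dk\,.
\]
Its standard properties are listed in Lemma \ref{free}.
\item Constants in $\lesssim$ may depend on $a,b,w,\varphi$, the potential and other fixed functions. They never depend on the parameters $T,L,t,\ell,\lambda,\xi,\eps$.
\end{enumerate}

\section{Convergence of the Cook integral}

In this section, $V$ has the form \eqref{dec}, but \eqref{L2} is not assumed. We fix $0<a<b$ and suppose that $w$ is integrable and that, for some $c>0$,
\begin{equation}\label{w}
|q(x)|\le w(|x|),\qquad c(1+r)^{-2}\le w(r)\le a^2/4\,.
\end{equation}
Put $\nabla_Q=\nabla-Q$. For test functions, \eqref{dec} gives
\begin{equation}\label{form}
\langle Hv_1,v_2\rangle=\int\nabla_Qv_1\cdot\overline{\nabla_Qv_2}+(p+q)v_1\bar v_2\,.
\end{equation}
Since $V$ and $q$ are bounded, $\|\nabla_Qv\|+\|\sqrt p\,v\|\lesssim\|v\|_{H^1}$, and \eqref{form} extends to the form domain $H^1$. In particular, $H\ge-a^2/4$. For $T\ge1$, let $w_T=w+\frac{a^2}{4T}1_{[0,T]}$ and
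\[
\|v\|_{(T)}^2\df\int|\nabla_Qv|^2+(p+w_T)|v|^2,\qquad
\|g\|^*_{(T)}\df\sup_{v\in H^1,\ \|v\|_{(T)}\le1}|\langle g,v\rangle|\,.
\]
Note that $w_T\le a^2/2$ and that $\int w_T\,dr$ does not depend on $T$. If $m$ is Lipschitz, $|m|\le M$ and $|\nabla m|\le M\sqrt{w_T}$, then multiplication by $m$ increases each of these norms by at most the factor $2M$.

\begin{lemma}\label{l1}
Let $\Omega=\{k:\Re k\ge0,\ \Im k>0,\ a\le|k|\le b\}$. Take $k\in\Omega$, $\eps\ge0$, and compactly supported $g_1,g_2\in L^2$. Then $v=e^{-ikr}R_{k^2+i\eps}e^{ikr}g_1$ satisfies
\[
\|v\|_{(T)}\lesssim\frac{\|g_1\|^*_{(T)}}{\Im k},\qquad
|\langle v,g_2\rangle|\lesssim\frac{\|g_1\|^*_{(T)}\|g_2\|^*_{(T)}}{\Im k}\,.
\]
\end{lemma}

\begin{proof}
Define
\[
\rho(r)=\int_0^r\sqrt{1-2w_T(s)/a^2}\,ds,\qquad\rho_n(r)=\rho(\min(r,n)),\qquad m=e^{ik(r-\rho)}\,.
\]
We have $0\le r-\rho\lesssim1$ and $0\le1-\rho'\le2w_T/a^2\lesssim\sqrt{w_T}$. So $m^{\pm1}$ are uniformly bounded multipliers in both norms.

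Let $n$ be so large that $g_1$ and $g_2$ are supported in $\{r<n\}$. Put $U=R_{k^2+i\eps}e^{ikr}g_1$ and $v_n=e^{-ik\rho_n}U\in H^1$. We test the equation for $U$ with $e^{i\bar k\rho_n}v_n$ and use \eqref{form}:
\begin{multline*}
\langle mg_1,v_n\rangle=\int|\nabla_Qv_n|^2+(p+q)|v_n|^2+2k\int\nabla\rho_n\cdot\Im(\bar v_n\nabla v_n)\\
-\int\bigl(k^2(1-|\nabla\rho_n|^2)+i\eps\bigr)|v_n|^2\,.
\end{multline*}
Divide by $k$ and take the imaginary part. The middle integral drops out, and the term with $\eps$ has the same sign as the others. Hence
\[
\frac{\Im k}{|k|}\int|\nabla_Qv_n|^2+\bigl(p+q+|k|^2(1-|\nabla\rho_n|^2)\bigr)|v_n|^2\le|\langle mg_1,v_n\rangle|\,.
\]
Since $q+|k|^2(1-|\nabla\rho_n|^2)\ge w_T$, we obtain $\|m^{-1}v_n\|_{(T)}\lesssim\|g_1\|^*_{(T)}/\Im k$. The function $m^{-1}v_n\in H^1$ equals $v$ for $r<n$, and both estimates follow.
\end{proof}

We now pass to the real axis. Fix a compact interval $J\subset(a,b)$. For $\beta\in C^2$ supported in $J$, set
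\[
\widetilde\beta(k)=\bigl(\beta(\Re k)+i\Im k\,\beta'(\Re k)\bigr)\chi(\Im k/c_0)\,,
\]
where $c_0$ is so small that $\widetilde\beta$ vanishes in the upper half-plane outside $\Omega$. If $\Phi$ is analytic near $\overline\Omega\cap\supp\widetilde\beta$, the Stokes formula gives
\begin{equation}\label{st}
\int_\R\beta\,\Phi\,dk=2i\iint_\Omega\Phi\,\bar\partial\widetilde\beta,\qquad|\bar\partial\widetilde\beta(k)|\lesssim\|\beta\|_{C^2}\Im k\,.
\end{equation}
The next lemma plays the role that orthogonality of the Krein system has in \cite{dm}.

\begin{lemma}\label{l2}
For such $\beta$, all $\lambda\in\R$, $\eps>0$, and compactly supported $g_1,g_2\in L^2$,
\[
\left|\int\beta(k)e^{i\lambda k}\langle R_{k^2+i\eps}e^{ikr}g_1,e^{ikr}g_2\rangle dk\right|\lesssim\|\beta\|_{C^2}\|g_1\|^*_{(T)}\|g_2\|^*_{(T)}\,.
\]
\end{lemma}

\begin{proof}
By polarization, we can take $g_1=g_2=g$. The function
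\[
\Phi(k)=\langle e^{-ikr}R_{k^2+i\eps}e^{ikr}g,g\rangle
\]
is analytic because $g$ has compact support. If $\lambda\ge0$, then $|e^{i\lambda k}|\le1$ in $\Omega$, and the claim follows from \eqref{st} and Lemma \ref{l1}.

If $\lambda<0$, write $\Phi=\overline\Phi+2i\Im\Phi$ on $J$. The term with $\overline\Phi$ reduces to the first case by conjugation. Since $\Im\Phi\ge0$ on the real axis, the other term is at most $2\|\beta\|_\infty\Im\int\beta_0\Phi\,dk$, where $\beta_0\in C_c^\infty(a,b)$ is a fixed nonnegative function equal to $1$ on $J$. This is the case $\lambda=0$.
\end{proof}

Let $g\in L^2$ have compact support. Then $\|\psi_sg\|$ decays rapidly as $|s|\to\infty$. Inserting the definition of $\psi_s$, we get for $f\in L^2$ and $\eps>0$
\begin{equation}\label{ret}
\int_{s'}^\infty e^{-\eps(s-s')}\langle e^{is'H}f,e^{isH}\psi_sg\rangle ds=-i\int\overline{\varphi(k)}e^{is'k^2}\langle R_{k^2+i\eps}f,e^{ikr}g\rangle dk\,.
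\end{equation}
For a bounded function $\theta$, define
\[
\mathcal B(\theta)\df\iint_{s'<s}\theta(s')\langle e^{is'H}\psi_{s'}g,e^{isH}\psi_sg\rangle\,ds'ds\,.
\]
Observe that, for $-\infty\le\tau<\infty$,
\begin{equation}\label{sq}
\left\|\int_\tau^\infty e^{isH}\psi_sg\,ds\right\|^2=2\Re\mathcal B(1_{(\tau,\infty)})\,.
\end{equation}

\begin{lemma}\label{l3}
Let $g\in L^2$ have compact support. Then
\begin{equation}\label{bes}
\left\|\int_\R e^{isH}\psi_sg\,ds\right\|\lesssim\|g\|^*_{(T)}\,.
\end{equation}
If $\vartheta\in C_c^\infty(\R)$ is fixed and $\theta(s)=\vartheta((s-t)/\ell)$ with $t\in\R$, $\ell\ge1$, then
\begin{equation}\label{lev}
|\mathcal B(\theta)|\lesssim\|g\|^*_{(T)}\sup_{\xi\in\R}\frac{\|e^{i\xi r/\ell}g\|^*_{(T)}}{1+|\xi|}\,.
\end{equation}
\end{lemma}

\begin{proof}
Take $f=\theta(s')\psi_{s'}g$ in \eqref{ret} and integrate in $s'$. This gives
\[
\mathcal B(\theta)=-i\lim_{\eps\to0}\int\overline{\varphi(k)}\langle R_{k^2+i\eps}M_kg,e^{ikr}g\rangle dk,\qquad M_k(r)\df\int\theta(s)e^{isk^2}\psi_s(r)ds\,.
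\]
If $\theta=1$, then $M_k=\pi k^{-1}\varphi(k)e^{ikr}$, so \eqref{bes} follows from \eqref{sq} and Lemma \ref{l2}.

For the second estimate, put $\Theta(\tau)=\int\vartheta(s)e^{-is\tau}ds$. Substituting $k+\xi/\ell$ for the variable of integration in $\psi_s$, we get the exact formula
\[
\overline{\varphi(k)}M_k=e^{ikr}\int e^{-it\xi^2/\ell^2}\,e^{-2it\xi k/\ell}\,\beta_\xi(k)\,e^{i\xi r/\ell}\,d\xi\,,
\]
where $\beta_\xi(k)=\overline{\varphi(k)}\varphi(k+\xi/\ell)\Theta(\xi(2k+\xi/\ell))$. On the support of $\beta_\xi$ we have $2k+\xi/\ell\ge2a$. Therefore $\|\beta_\xi\|_{C^2}\lesssim(1+|\xi|)^{-3}$. It remains to apply Lemma \ref{l2} with $\lambda=-2t\xi/\ell$ and integrate in $\xi$.
\end{proof}

{\bf Definition.} Put $e[v]=(|\nabla_Qv|^2+(p+w)|v|^2)^{1/2}$. We call $g$ a source if $(1+r)^{-N}g\in L^2$ for some $N$ and there is a nonnegative $F\in L^2(\R^d)$, its majorant, such that
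\[
|\langle g,v\rangle|\le\int F\,e[v]\,dx
\]
for all compactly supported $v\in H^1$.
\smallskip

Sources form a linear space. If $m$ is Lipschitz and compactly supported, $|m|\le M$ and $|\nabla m|\le M\sqrt{w_T}$, then
\begin{equation}\label{mult}
\|mg\|^*_{(T)}\le2M\|F\|_{L^2(\supp m)}\,.
\end{equation}
By \eqref{w}, this applies to $m=\chi_{L'}-\chi_L$, $1\le L<L'$, with $M\lesssim1$. All our existence results rest on the following theorem.

\begin{theorem}\label{cook}
If $g$ is a source, then $Z(t)=\int_0^te^{isH}\psi_sg\,ds$ converges in the mean to some $Z_\infty$ as $t\to+\infty$. If its majorant satisfies $\int_{L<r<2L}F^2=o(1/\log L)$, then also $\Lambda(Z(t)-Z_\infty)\to0$, where $\Lambda=(H+a^2)^{-1/2}$.
\end{theorem}

\begin{proof}
We repeatedly use that $\psi_s(r)$ decays rapidly outside the region $2as<r<2bs$, see \eqref{dec2}. By \eqref{bes} and \eqref{mult},
\begin{equation}\label{tail}
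\left\|\int_\R e^{isH}\psi_s(\chi_{L'}-\chi_L)g\,ds\right\|\lesssim\|F\|_{L^2(r>L)}\,.
\end{equation}
The integral over $s<0$ converges absolutely even without a cutoff. So the limit
\[
Z_\infty\df\lim_{L\to\infty}\int_0^\infty e^{isH}\psi_s\chi_Lg\,ds
\]
exists, and $Z_\infty-Z(\tau)$ is the limit of the same integral taken over $s>\tau$.

Fix a large $t$ and set
\[
m_t=\chi_{6bt}-\chi_{at},\qquad\delta=\|F\|_{L^2(at\le r\le12bt)},\qquad X(\tau)=\int_\tau^\infty e^{isH}\psi_sm_tg\,ds\,.
\]
Let $\tau\in[t,3t]$ and split $\chi_L=\chi_{at}+m_t+(\chi_L-\chi_{6bt})$. The first term contributes $O(t^{-1})$. For the third one, we can extend the time integral to $\R$ at the cost of $O(t^{-1})$ and use \eqref{tail}. Hence
\begin{equation}\label{red}
\sup_{t\le\tau\le3t}\|Z_\infty-Z(\tau)-X(\tau)\|\to0,\qquad t\to\infty\,.
\end{equation}

Choose a smooth probability density $\eta$ that vanishes outside $[1,2]$ and is positive inside. Let $N(s)=\int_{-\infty}^s\eta$. With $\mathcal B$ defined for $m_tg$, formula \eqref{sq} gives
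\[
\mu(\ell)\df\int\eta(y)\|X(t+\ell y)\|^2dy=2\Re\mathcal B\bigl(N((\cdot-t)/\ell)\bigr)\,.
\]
So $\mu(\ell)-\mu(2\ell)=2\Re\mathcal B(\vartheta((\cdot-t)/\ell))$, where $\vartheta(s)=N(s)-N(s/2)\in C_c^\infty$. Take $T=12bt$. For $\ell\ge\sqrt t$ we have $|\nabla(m_te^{i\xi r/\ell})|\lesssim(1+|\xi|)\sqrt{w_T}$, because $w_T\gtrsim1/t$ on the support of $m_t$. Now \eqref{lev} and \eqref{mult} yield
\[
|\mu(\ell)-\mu(2\ell)|\lesssim\delta^2,\qquad\ell\ge\sqrt t\,.
\]
If $\ell\ge6bt/a$, the wave has left the support of $m_t$ and $\mu(\ell)\lesssim t^{-2}$. Summing over dyadic scales, we arrive at
\begin{equation}\label{chain}
\mu(\ell)\lesssim\delta^2\bigl(1+\log(t/\ell)\bigr)+t^{-2},\qquad\sqrt t\le\ell\le t\,.
\end{equation}

Take $\ell=t$. Since $\delta\to0$, relations \eqref{red} and \eqref{chain} show that the average of $\|Z-Z_\infty\|^2$ over $[9t/4,11t/4]$ tends to zero. This implies convergence in the mean.

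Under the additional hypothesis, $\delta^2\log t\to0$. Taking $\ell=\sqrt t$, we find $\tau\in[t,t+2\sqrt t]$ with $\|X(\tau)\|=o(1)$. For $s\ge t$ we have $|\psi_s|+|\psi_s'|\lesssim t^{-1/2}$, so the definition of a source gives
\[
|\langle\psi_sm_tg,v\rangle|\lesssim t^{-1/2}\delta\|v\|_{H^1}\,.
\]
As $\Lambda$ maps $L^2$ to $H^1$, we get $\|\Lambda\psi_sm_tg\|\lesssim t^{-1/2}\delta$ and thus $\|\Lambda(X(t)-X(\tau))\|\lesssim\delta$. Together with \eqref{red}, this proves the second claim.
\end{proof}

\section{Oscillating potentials: proof of Theorem \ref{t1}}

Complex conjugation reverses time, so here and in the next section we only consider $t\to+\infty$. Suppose $u\in H^2_{\rm loc}$ vanishes near the origin and $u,\nabla u,\Delta u$ become square integrable after division by a power of $1+r$. Since $i\partial_t\psi_t=-\psi_t''$, we have
\begin{equation}\label{der}
\frac d{dt}e^{itH}(\psi_tu)=ie^{itH}\bigl(\psi_tHu-2\psi_t'\mathcal Du\bigr)\,.
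\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{t1}]
By linearity and density, it suffices to consider $f$ given by
\begin{equation}\label{f}
\widehat f(k\omega)=k^{-(d-1)/2}\varphi(k)h(\omega),\qquad k>0\,,
\end{equation}
where $\varphi\in C_c^\infty(a,b)$ and $h\in C^\infty(S)$.

We first reduce the problem to the case \eqref{w}. Choose $L$ with $w(L)\le a^2/8$ and let $H'=H-q1_{r<L}$. This operator satisfies \eqref{w} with the short-range function $\min(w,a^2/8)+\frac{a^2}8(1+r)^{-2}$. The heat kernels of $H$ and $H'$ have Gaussian bounds. Therefore, for every bounded interval $I$, the operator $1_I(H)(H-H')1_I(H')$ is a product of two Hilbert--Schmidt operators. Since $H$ and $H'$ have the same domain, Birman's theorem \cite[Theorem XI.10]{rs} shows that $e^{itH}e^{-itH'}$ converges strongly on the a.c.\ subspace of $H'$. By the intertwining property, any limit of $e^{itH'}e^{-itH_0}f$, strong or in the mean, lies in that subspace. So it is enough to treat $H'$, and we assume \eqref{w}.

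Put $u=(1-\chi_1)r^{-(d-1)/2}h(\omega)$ and $Y(t)=e^{itH}(\psi_tu)$. By \eqref{as2},
\[
e^{itH}e^{-itH_0}f=c_dY(t)+o(1)\,.
\]
Consider the terms in \eqref{der}. The function $\mathcal Du$ has compact support, so $\|\psi_t'\mathcal Du\|$ is integrable in $t$. So is $\|\psi_tqu\|\lesssim w(2at)+(1+t)^{-2}$. The remaining term is $\psi_tg$ with the bounded function $g=(H-q)u$. By \eqref{form}, $g$ is a source with the majorant
\[
F=\bigl(|\nabla_Qu|^2+p|u|^2\bigr)^{1/2}\lesssim\bigl(|Q|+\sqrt p+r^{-1}\bigr)r^{-(d-1)/2}1_{r>1}\,.
\]
Indeed, $F\in L^2$ by \eqref{L2}. Theorem \ref{cook} shows that $Y(t)$ converges in the mean to some $Y_\infty$. This proves the first claim and gives $\|Y_\infty\|=\lim\|Y(t)\|$.

Next, $\int_{L<r<2L}F^2\lesssim E(L)+L^{-1}$. So, under \eqref{log}, $\Lambda(Y(t)-Y_\infty)\to0$. Since $Y(t)$ is bounded and $\Lambda$ has dense range, $Y(t)\to Y_\infty$ weakly. The norms converge too, hence the convergence is strong.
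\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{c1}]
Apply Theorem \ref{t1} with $p=0$ and with $q-|Q|^2$ in place of $q$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{c2}]
Let $w=C(1+r)^{-1-\eps}$. Since $H+w\ge0$, the Allegretto--Piepenbrink theorem \cite[Section C.8]{si} provides a positive solution $\phi\in C^1$ of $(H+w)\phi=0$. Then \eqref{dec} holds with $Q=\nabla\phi/\phi$, $p=0$ and $q=-w$. The inequality for $H_0-V$ gives
\[
\|\nabla_Qv\|^2=\|\nabla v\|^2+\int(V+w)|v|^2\le2\|\nabla v\|^2+2\int w|v|^2\,.
\]
Taking $v=(\chi_{2L}-\chi_{L/2})r^{-(d-1)/2}$, we obtain $E(L)\lesssim L^{-1}+L^{-\eps}$. So Theorem \ref{t1} applies.
\end{proof}

\noindent{\bf Remark.} Completeness can fail under the hypotheses of Theorem \ref{t1}. Let $d\ge3$, $x=(x_1,x')$, $\phi=(1+|x'|^2)^{-d}$ and $V=\Delta\phi/\phi$. For $Q=\nabla\phi/\phi$, we have $E(L)\lesssim L^{-1}\log L$. The states $f(x_1)\phi(x')$ are absolutely continuous and stay near the $x_1$-axis, so they are orthogonal to the range of $W^\pm$.

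\section{Nonnegative potentials: proof of Theorem \ref{t3}}

We use section 2 with $Q=0$, $p=V$, $q=0$ and $w=\frac{a^2}4(1+r)^{-2}$, where $a<1<b$ are arbitrary. Let $G(r)$ be the kernel of $(H_0+1)^{-1}$. It is decreasing, $e^rr^{(d-1)/2}G(r)$ has a positive limit, and $G(|r\omega-y|)/G(r)\to e^{\omega\cdot y}$ as $r\to\infty$. Define
\[
\pi_\omega(y)\df\mathbb E\exp\Bigl(-\frac12\int_0^\infty V(y+B_s+s\omega)ds\Bigr)\,.
\]
By the Markov property and positivity of the transition density, $\pi_\omega$ is either positive everywhere or identically zero. The first case occurs exactly for $\omega\in\Sigma$.

\begin{lemma}\label{amp}
Let $f\in L^2$ have compact support and let $U=R_{-1}f$. As $r\to\infty$,
\[
\frac{U(r\omega)}{G(r)}\to A_f(\omega)\df\int f(y)e^{\omega\cdot y}\pi_\omega(y)dy\quad\text{in }L^2(S)\,.
\]
\end{lemma}

\begin{proof}
We can assume $f\ge0$. Let $V_n=V1_{r<n}$ and $U_n=(H_0+V_n+1)^{-1}f$. Then $0\le U\le U_n$ and $U_n=G*(f-V_nU_n)$. So, uniformly in $\omega$,
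\[
\frac{U_n(r\omega)}{G(r)}\to A_n(\omega)\df\int(f-V_nU_n)e^{\omega\cdot y}dy=\int f\phi_n\,,
\]
where $\phi_n=e^{\omega\cdot y}-(H_0+V_n+1)^{-1}V_ne^{\omega\cdot y}$. By the Feynman--Kac formula, $e^{-\omega\cdot y}\phi_n$ is the function $\pi_\omega$ constructed for $V_n$. Hence $A_n$ decreases to $A_f$. It follows that $U/G$ is bounded for large $r$ and that
\begin{equation}\label{up}
\limsup_{r\to\infty}U(r\omega)/G(r)\le A_f(\omega)\,.
\end{equation}

Put $I(s)=\int_Se^{s\omega_1}d\omega$. The integral $\int_SG(|r\omega-y|)d\omega$ equals $G(r)I(|y|)$ for $|y|<r$. For $|y|>r$, it equals $G(|y|)I(r)\le G(r)I(|y|)$. Since $U=G*(f-VU)$, for large $r$ we get
\[
\int_S\frac{U(r\omega)}{G(r)}d\omega\ge\int(f-VU)I=\lim_n\int(f-V_nU)I\ge\lim_n\int_SA_n=\int_SA_f\,.
\]
Together with \eqref{up} and boundedness, this gives convergence in $L^1(S)$ and hence in $L^2(S)$.
\end{proof}

\begin{lemma}\label{src}
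Let $k\in\Omega$, let $f\in L^2$ be supported in $\{r<L\}$, $L\ge1$, and let $h\in C^\infty(S)$. Put $u=(1-\chi_L)h\,e^{-ikr}R_{k^2}f$. Then $Hu$ and $\mathcal Du$ are sources that belong to $L^2$.
\end{lemma}

\begin{proof}
Write $u=mv$ with $m=(1-\chi_L)h$. Lemma \ref{l1} gives $e[v]\in L^2$. Therefore $e[u]\in L^2$ and $\mathcal Du\in L^2$. On the support of $m$ we have $Hv=2ik\mathcal Dv$, so
\[
Hu-2ik\mathcal Du=-2\nabla m\cdot\nabla v-v\Delta m-2ik(\partial_rm)v\,.
\]
Since $\partial_rm$ has compact support, the right-hand side is bounded by a constant times $e[v]/(1+r)$. It is thus a source in $L^2$. Hence $Hu\in L^2$, and $Hu$ is a source with the majorant $e[u]$ by \eqref{form}. The claim for $\mathcal Du$ follows by subtraction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t3}]
Let $\mathcal K$ be the subspace of those $f$ for which $\widehat f$ vanishes outside the cone over $\Sigma$. We must show that $\mathcal M^+=\mathcal K$.

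{\it Sufficiency.} Fix a nonzero $f_0\ge0$ in $L^2$ with compact support. The function $A_{f_0}$ is bounded and is positive exactly on $\Sigma$. Construct $u$ from $f_0$ as in Lemma \ref{src}, with $k=i$. The derivative $\psi_t'$ is the outgoing wave that corresponds to $ik\varphi(k)$. So Theorem \ref{cook} applies to both terms in \eqref{der}, and $e^{itH}(\psi_tu)$ converges in the mean.

By Lemma \ref{amp}, $r^{(d-1)/2}u(r\omega)$ converges in $L^2(S)$ to a positive multiple of $hA_{f_0}$. In view of \eqref{as2}, $\mathcal M^+$ contains the function \eqref{f} with $hA_{f_0}$ in place of $h$. These functions span a dense subspace of $\mathcal K$, so $\mathcal K\subset\mathcal M^+$.

{\it Necessity.} Let $h\in L^2(S)$ vanish on $\Sigma$. Fix a nonzero $\zeta\in C_c^\infty(1,2)$, $\zeta\ge0$, and put
\[
g_T=T^{-1}\zeta(r/T)r^{-(d-1)/2}h(\omega)\,.
\]
Then $\|g_T\|^*_{(2T)}\le\|w_{2T}^{-1/2}g_T\|\lesssim1$. We claim that, for every source $g\in L^2$,
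\begin{equation}\label{v1}
\lim_{T\to\infty}\langle e^rR_{-1}e^{-r}g,g_T\rangle=0\,.
\end{equation}
For $\chi_Lg$ this follows from Lemma \ref{amp}, because the amplitude vanishes outside $\Sigma$. By Lemma \ref{l1} and \eqref{mult}, the contribution of $(\chi_{L'}-\chi_L)g$ is $O(\|F\|_{L^2(r>L)})$, uniformly in $T$ and $L'$. Letting $L'\to\infty$ for fixed $T$, then $T\to\infty$ and $L\to\infty$, we get \eqref{v1}.

Now take a compactly supported $f_1\in L^2$ and $k\in\Omega$. Construct $u$ from $f_1$ as in Lemma \ref{src}, with the angular factor equal to $1$. Then $g=Hu+2\mathcal Du$ is a source in $L^2$, and $(H+1)e^{-r}u=e^{-r}g$ with $e^{-r}u\in H^2$. So \eqref{v1} implies
\[
\Phi_T(k)\df\langle e^{-ikr}R_{k^2}f_1,g_T\rangle\to0,\qquad T\to\infty\,.
\]
Lemma \ref{l1} gives $|\Phi_T(k)|\lesssim1/\Im k$, and the same bound holds with $R_{k^2+i\eps}$ in place of $R_{k^2}$. We use \eqref{ret} with $s'=0$ and \eqref{st} with $\beta=\bar\varphi$, and let $\eps\to0$. By dominated convergence,
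\begin{equation}\label{v2}
\int_0^\infty\langle f_1,e^{isH}\psi_sg_T\rangle ds=2\iint_\Omega\Phi_T\,\bar\partial\widetilde\beta\to0,\qquad T\to\infty\,.
\end{equation}

Consider the uniformly bounded operators
\[
P_T=\frac1T\int_0^{T/a}e^{isH}\zeta(r/T)e^{-isH_0}ds\,.
\]
By \eqref{dec2}, the part $s>T/a$ of the integral in \eqref{v2} is negligible. So \eqref{as2} and \eqref{v2} show that $P_Tf\to0$ weakly for $f$ given by \eqref{f}. By density, the same is true for every $f\perp\mathcal K$ with $\widehat f$ supported in $a\le|\xi|\le b$. If such an $f$ belongs to $\mathcal M^+$, then $e^{-isH}W^+f-e^{-isH_0}f\to0$ in the mean, and \eqref{as1} gives
\begin{align*}
0=\lim_{T\to\infty}\langle P_Tf,W^+f\rangle&=\lim_{T\to\infty}\frac1T\int_0^{T/a}\langle\zeta(r/T)e^{-isH_0}f,e^{-isH_0}f\rangle ds\\
&=\int\zeta(s)ds\int\frac{|\widehat f(\xi)|^2}{2|\xi|}d\xi\,.
\end{align*}
Hence $f=0$. The subspace $\mathcal M^+\ominus\mathcal K$ reduces $H_0$ and $a,b$ are arbitrary, so this subspace is trivial.
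\end{proof}

\noindent{\bf Remark.} We do not know whether the limits in Theorem \ref{t3} are always strong. We also do not know whether the pointwise bound on $Q$ in Corollary \ref{c1} can be replaced by \eqref{L2}. Besides giving \eqref{L2}, that bound is needed only to control the negative part of $H$.

\section{Appendix}

We record the facts about free evolution used above and then construct the example.

\begin{lemma}\label{free}
We have $|\psi_t|+|\psi_t'|\lesssim|t|^{-1/2}$ and, for every $N$ and $r\ge0$,
\begin{equation}\label{dec2}
|\psi_t(r)|+|\psi_t'(r)|\le C_N(1+r+|t|)^{-N}\quad\text{unless }2at<r<2bt\,.
\end{equation}
For $f\in L^2(\R^d)$ and $t\to+\infty$,
\begin{equation}\label{as1}
\bigl\|e^{-itH_0}f-(2it)^{-d/2}e^{ir^2/(4t)}\widehat f(x/(2t))\bigr\|\to0\,.
\end{equation}
If $f$ is given by \eqref{f} with $h\in L^2(S)$, and $c_d=(2\pi)^{-1/2}e^{-i\pi(d-1)/4}$, then
\begin{equation}\label{as2}
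\bigl\|e^{-itH_0}f-c_d\psi_t(r)r^{-(d-1)/2}h(\omega)\bigr\|\to0\,.
\end{equation}
\end{lemma}

\begin{proof}
The first bound is the dispersive estimate on the line. Outside the indicated region, $|r-2kt|\gtrsim r+|t|$ on $\supp\varphi$, and integration by parts gives \eqref{dec2}. The explicit kernel of $e^{-itH_0}$ shows that the norm in \eqref{as1} equals $\|(e^{ir^2/(4t)}-1)f\|$. Comparing \eqref{as1} with its one-dimensional version for $\psi_t$, we get \eqref{as2}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t2}]
Let $t_n=2^{n^2}$ and $\eps_n^2=2\pi/(t_n\log t_n)$. Take a real $\zeta\in C_c^\infty(1/2,3)$ equal to $1$ on $[3/4,2]$, and put
\[
\gamma(r)=\sum_{n\ge1}2\eps_n\zeta(r/t_n)\sin\frac{r^2}{2t_n},\qquad V=\gamma'(r),\qquad Q=\gamma(r)\omega\,.
\]
Then $V=\dv Q+q$ with $q=-(d-1)\gamma/r=O(r^{-3/2})$. The required pointwise bounds hold, and $|Q|^2$ has a short-range majorant because $\sum\eps_n^2t_n<\infty$.

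Fix a large $n$ and write $t=t_n$, $\eps=\eps_n$. We build an approximate solution for times $s$ between $s_1=3t/4$ and $s_2=t-\sqrt t$. It is supported in $3t/4\le r\le2t$, where $V=2\eps(r/t)\cos(r^2/(2t))$. Set
\[
S_j=\frac{r^2}{4s}+\frac{jr^2}{2t},\qquad\Delta_j=\partial_sS_j+(\partial_rS_j)^2=\frac{r^2}{t^2}\cdot\frac{j(t+js)}s\,.
\]
For a nonzero $\phi\in C_c^\infty(1,2)$, define $\Psi=\sum_{j=-2}^1u_je^{iS_j}$, where
\[
u_0=s^{-1/2}\phi(r/s)e^{i\Gamma(s)},\qquad u_{\pm1}=-\frac{\eps r}{t\Delta_{\pm1}}u_0,\qquad u_{-2}=-\frac{\eps r}{t\Delta_{-2}}u_{-1}\,,
\]
\[
\Gamma'(s)=\eps^2\Bigl(\frac s{s+t}+\frac s{s-t}\Bigr),\qquad\Gamma(s_1)=0\,.
\]
We put $u_j=0$ for all other $j$. Then $(i\partial_s+\partial_r^2-V)\Psi$ is the sum over $j$ of $e^{iS_j}$ times
\[
-\Delta_ju_j-\frac{\eps r}t(u_{j-1}+u_{j+1})+i\bigl(\partial_s+2(\partial_rS_j)\partial_r+\partial_r^2S_j\bigr)u_j+\partial_r^2u_j\,.
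\]
For $j=0$, only $\partial_r^2u_0$ survives, by the choice of $\Gamma$. For $j=\pm1,-2$, the term $-\Delta_ju_j$ cancels the coupling to the amplitude from which $u_j$ was defined. In $L^2(dr)$,
\[
\|u_1\|\lesssim\eps,\qquad\|u_{-1}\|\lesssim\frac{\eps t}{t-s},\qquad\|u_{-2}\|\lesssim\frac{\eps^2t}{t-s}\,.
\]
A derivative in $r$ costs a factor $O(1/t)$, and a derivative in $s$ costs $O(1/(t-s))$. Therefore
\[
\bigl\|(i\partial_s-H)\bigl(r^{-(d-1)/2}\Psi\bigr)\bigr\|\lesssim\frac{\eps t}{(t-s)^2}+\eps^2\,,
\]
where the right-hand side also absorbs the centrifugal term $O(t^{-2})$. Its integral over $[s_1,s_2]$ is $O(\eps\sqrt t)=o(1)$. Moreover, $\|\Psi-u_0e^{iS_0}\|\lesssim\eps\sqrt t$ and
\[
\Gamma(s_2)=-\eps^2t\bigl(\tfrac12\log t+O(1)\bigr)=-\pi+o(1)\,.
\]
By \eqref{as1}, there is a fixed $f\ne0$ such that $e^{-isH_0}f=r^{-(d-1)/2}s^{-1/2}e^{iS_0}\phi(r/s)+o(1)$. The Duhamel formula now gives
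\[
e^{is_1H}e^{-is_1H_0}f=-e^{is_2H}e^{-is_2H_0}f+o(1),\qquad n\to\infty\,.
\]
So $e^{isH}e^{-isH_0}f$ has no limit.
\end{proof}

\end{document}
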